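# The Mobility Edge of Constant Degree Erdős–Rényi Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large fixed $d$, we locate the Anderson transition of the adjacency operator of the Poisson Galton–Watson tree of mean $d$, the local limit of $\mathcal G(N,\frac dN)$. The transition takes place at an energy $E_c=d+1+O(1/d)$, far beyond the semicircle edge $2\sqrt d$. We determine the spectral type everywhere outside two windows of width $e^{-cd^2}$ around $\pm E_c$. Between the windows, the spectrum is purely absolutely continuous apart from finitely supported eigenfunctions. Beyond them it is pure point, with exponentially decaying eigenfunctions. For $\mathcal G(N,\frac dN)$ this gives a transition from escape to confinement of wave packets at $E_c$, and a linear number of delocalized eigenvectors in every fixed energy interval between the windows.

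The graph has no continuous random parameter to average over. We show that its branching generates one, uniformly in the distance of the spectral parameter from the real axis.

## 1 Introduction

Whether the eigenvectors of a random matrix spread out or concentrate is a central question of spectral theory and mathematical physics. An energy separating the two behaviors is called a *mobility edge*. The adjacency matrix $A_N$ of the Erdős–Rényi graph $\mathcal G(N,\frac dN)$ with $d$ fixed is among the simplest matrices expected to have one. See Guionnet's survey [Gui21] for this model and its open problems.

For $d$ of order $\log N$, Alt, Ducatez and Knowles proved delocalization in the semicircle bulk $(-2\sqrt d,2\sqrt d)$ and localization near the ends of the spectrum [ADK21, ADK23]. For part of this range of $d$ they found a mobility edge at $2\sqrt d$ [ADK24]. For constant $d$, Hiesmayr and McKenzie [HM23] proved that the top eigenvectors are localized around vertices of nearly maximal degree. The corresponding eigenvalues diverge with $N$, so this leaves open how far down localization extends.

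At energies that do not depend on $N$, the relevant object is the local limit of the graph. This is the Galton–Watson tree $T$ with root $o$ and Poisson($d$) offspring. Let $A$ be its adjacency operator and $\mu_v$ the spectral measure at the vertex $v$. The eigenvalue distribution of $A_N$ converges to $\bar\mu=\mathbb E\mu_o$ [BL10]. This measure has an atom at each point of the countable dense set $\mathbb A$ of eigenvalues of finite trees [Sal15], and it has a continuous part exactly when $d>1$ [BSV17]. Extended states were constructed by Arras and Bordenave.

**Theorem 1.1** ([AB23]). *Let $\epsilon>0$ and let $d$ be large enough. Almost surely on the event that $T$ is infinite, $\mu_o$ has a nonzero absolutely continuous part. The expected mass of this part is at least $1-\epsilon$.*

The energies they find lie in the semicircle bulk and form a set with dense complement. They expect the upper part of the spectrum to be pure point, because of the vertices of large degree.

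### 1.1 Main results

Let $\mathcal F\subset\ell^2(T)$ be the closed span of the finitely supported eigenfunctions of $A$. Their eigenvalues lie in $\mathbb A$. Write $|x|$ for the distance from $x$ to $o$, and set
$$\tau=e^{-d^2/1000},\qquad \kappa=\frac{\tau}{20d}.$$

**Theorem 1.2.** *There is a constant $d_0$ such that for every $d\ge d_0$ there is a number*
$$E_c=d+1+O(1/d)$$
*with the following property. Let $I_{\rm ext}=\{E:|E|<E_c-\tau\}$ and $I_{\rm loc}=\{E:|E|>E_c+\tau\}$. Almost surely:*

1. *The restriction of $A$ to $\mathcal F^\perp$ is purely absolutely continuous on $I_{\rm ext}$. If $T$ is infinite, the absolutely continuous part of $\mu_o$ has positive density almost everywhere on $I_{\rm ext}$.*
2. *The spectrum of $A$ in $I_{\rm loc}$ is pure point. The corresponding spectral subspace has an orthonormal basis of eigenfunctions $\psi$ with $\sum_x e^{\kappa|x|}|\psi(x)|<\infty$.*

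A vertex of degree $k\gg d$ creates a state of energy about $\sqrt k$. Informally, Theorem 1.2 says that these states hybridize into extended states until $k$ reaches about $d^2$, and stay localized from there on.

We deduce two statements about the finite graph, both for fixed $d\ge d_0$. The first says that in $I_{\rm ext}$ the atoms of $\bar\mu$ account for all but $o(N)$ of the eigenvectors that fail to spread out.

**Theorem 1.3.** *Let $I\subset I_{\rm ext}$ be a nonempty open interval and let $\epsilon>0$. Then $m(I):=\bar\mu(I\setminus\mathbb A)$ is positive. With high probability, every orthonormal eigenbasis of $A_N$ contains at least $(m(I)-\epsilon)N$ vectors $\mathbf v$ with eigenvalue in $I$ and $\|\mathbf v\|_\infty\le\epsilon$.*

The second concerns a wave packet started at vertex $1$. For a real, continuous, compactly supported function $\chi\not\equiv0$, let
$$\mathrm{Esc}(R,t)=\lim_{N\to\infty}\mathbb E\sum_{y:\,\mathrm{dist}(1,y)>R}\big|\big(e^{itA_N}\chi(A_N)\big)_{y1}\big|^2 .$$

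**Theorem 1.4.** *This limit exists. If $\operatorname{supp}\chi\subset I_{\rm loc}$, then $\sup_t\mathrm{Esc}(R,t)\to0$ as $R\to\infty$. If $\operatorname{supp}\chi\subset I_{\rm ext}$, then for every $R$,*
$$\liminf_{t\to\infty}\mathrm{Esc}(R,t)\ge\int_{\mathbb R\setminus\mathbb A}\chi^2\,d\bar\mu>0 .$$

### 1.2 Idea of proof

At an energy $E\gg\sqrt d$, the Green function decays by a factor of about $(E-d/E)^{-1}$ along each edge, while spheres grow by a factor $d$. It is therefore square summable, but it is summable only if $E-d/E>d$, that is, above roughly $d+1$. Suppose that the local energies of the high degree vertices have a density. Then the chance that two of them resonate is proportional to the Green function between them, so summability decides whether resonances occur at all distances.

The main difficulty is that this supposition is not literally true. The randomness is discrete, and finite branches produce poles at a dense set of energies. We begin with a moment inequality for the Green function that holds at every spectral parameter. It lets us find, inside the law of the Green function, a component of constant mass that solves a uniformly contracting recursion. A Fourier estimate shows that this component has a density. Since each vertex has about $d$ children, almost every vertex has a child in this component, and that child acts as a continuous random potential.

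Below $E_c$, we view the recursion for the Green function as a branching random walk on the hyperbolic plane. The density lets a trajectory turn around. As a result, more than one particle returns to a fixed ball on average, which is incompatible with real boundary values.

Above $E_c$, we bound fractional moments in a function space on which each step of the recursion is an isometry. An irregular vertex then costs only its probability, however resonant it is.

Finally, we pass from almost every energy to the spectral measures. We prove a Wegner estimate at a set of vertices that does not depend on the energy, and we show that the other vertices contribute only finitely supported eigenfunctions.

### 1.3 Related work

For the Anderson model on a regular tree, Abou-Chacra and Thouless [AT74] predicted that the mobility edge at weak disorder is near the edge of the $\ell^1$ spectrum. Aizenman [Aiz94] proved localization beyond that point. Aizenman and Warzel [AW13] discovered resonant delocalization and used it to prove the existence of extended states up to that point. The heuristic above is theirs. Large degrees were treated in [Bap14, AL25], random regular graphs with a potential in [LL26], and Lévy matrices in [ABL22]. All these works use disorder with a density. For the adjacency operator itself, Coste and Salez [CS21] studied extended states at zero energy. Becker and Oltman [BO26] excluded absolutely continuous spectrum for slightly supercritical percolation on regular trees.

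Several of our tools have earlier sources. Replacing complex numbers by Cauchy variables goes back to Lloyd [Llo69], and on trees to Miller and Derrida [MD94]. Hyperbolic geometry is used in [FHS07], and a random walk of Möbius maps in [BO26]. Our return argument follows the recurrence criterion for branching random walks [BP94]. Fractional moments are due to Aizenman and Molchanov [AM93], and the operators of Section 7 are of Kunz–Souillard type [KS80]. Section 8 adapts the argument of Simon and Wolff [SW86]. Robust vertices play the role that unique continuation plays in [BK05, DS20].

### 1.4 Negative energies

Multiplication by $(-1)^{|x|}$ conjugates $A$ to $-A$. We therefore treat only positive energies in Sections 5–7.

### 1.5 Extension of results

We do not determine the spectral type within $\tau$ of $\pm E_c$, and we do not treat small $d$. Theorem 1.3 gives no rate in $N$. Theorem 1.4 takes $N\to\infty$ before $t\to\infty$, so it does not assert localization of individual eigenvectors of $A_N$ in $I_{\rm loc}$. That would need a version of Proposition 4.6 on the finite graph at scale $1/N$.

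### 1.6 Overview of the paper

Section 2 collects standard tools. Section 3 defines $E_c$ and states the two fixed energy results. Section 4 proves the density estimates, and Section 5 shows that the Green function is concentrated outside the bulk. Sections 6 and 7 prove the fixed energy results. Section 8 proves Theorem 1.2, and Section 9 proves Theorems 1.3 and 1.4. Two estimates are deferred to the appendix.

## 2 Preliminaries

### 2.1 Notation

Throughout, $d$ exceeds a sufficiently large absolute constant. Constants $c,C$ are absolute unless stated otherwise. We write $u\succ v$ if $u$ is a child of $v$. The number of children of $v$ is $N_v$, and $T_v$ is the subtree rooted at $v$. A real variable $Y$ *has density at most $B$ on the event $\mathcal A$* if $\mathbb P(Y\in S,\mathcal A)\le B|S|$ for all Borel sets $S$.

Almost surely, $A$ and all the $A_{T_v}$ are essentially self-adjoint on finitely supported functions [BLS11, Proposition 7]. For $z=E+i\eta$ with $\eta>0$, let $G(x,y)=\langle\delta_x,(z-A)^{-1}\delta_y\rangle$. Let $g_v$ be the root entry of $(z-A_{T_v})^{-1}$. Then $\operatorname{Im}g_v<0$, and
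$$w_v:=\frac1{g_v}=z-\sum_{u\succ v}g_u,\qquad G(o,x)=\prod_{v\in[o,x]}g_v. \tag{2.1}$$
We often omit the subscript $o$.

### 2.2 Distributional identities

The subtrees $T_u$, $u\succ o$, form a Poisson process whose intensity is $d$ times the law of $T$. Let $T^{[n]}$ be formed from independent copies $T^0,\dots,T^n$ of $T$ by joining their roots $x_0,\dots,x_n$ in a path, and root it at $x_0$. Iterating the Mecke formula [LP17, Chapter 4] gives, for $F\ge0$,
$$\mathbb E\sum_{|x|=n}F(T,x)=d^n\,\mathbb EF(T^{[n]},x_n). \tag{2.2}$$
The tree $T$ is unimodular. Hence a property that holds almost surely at the root holds almost surely with any vertex as the root [AL07, Lemma 2.3].

Let $\mathrm{Ca}(w)$ be the law of $\operatorname{Re}w+|\operatorname{Im}w|\,\zeta$, where $\zeta$ is standard Cauchy. This is harmonic measure seen from $w$. If $Y\sim\mathrm{Ca}(w)$, then $1/Y\sim \mathrm{Ca}(1/w)$ and $\mathbb E\log|Y|=\log|w|$. Also $\mathrm{Ca}(w)*\mathrm{Ca}(w')=\mathrm{Ca}(w+w')$ when $w,w'$ lie in the same closed half-plane.

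Given $T$ and $z$, put independent variables $X_v\sim\mathrm{Ca}(g_v)$ on generation $n$. Define the earlier generations by
$$W_v:=\frac1{X_v}=E+\eta\zeta_v-\sum_{u\succ v}X_u, \tag{2.3}$$
with independent standard Cauchy variables $\zeta_v$. By (2.1) these constructions are consistent in $n$, so they extend to all of $T$. Conditionally on $T$, we have $X_v\sim \mathrm{Ca}(g_v)$ and $W_v\sim\mathrm{Ca}(w_v)$.

The marked subtrees of the children of $o$ again form a Poisson process, independent of $\zeta_o$. So (2.2) holds for marked trees, with the values on the path recomputed from (2.3).

### 2.3 Spectral properties of trees

We use the following standard facts [AW15]. Let $g(z)=\int(z-\lambda)^{-1}\mu(d\lambda)$ for a finite positive measure $\mu\neq0$.

* **(S1)** For almost every $E$, the limit $g(E+i0)$ exists and is finite and nonzero. The absolutely continuous part of $\mu$ has density $-\pi^{-1}\operatorname{Im}g(E+i0)$.
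* **(S2)** The singular part of $\mu$ is carried by the set where $-\operatorname{Im}g(E+i\eta)\to\infty$ as $\eta\to0$.
* **(S3)** For $0<s<1$ and a bounded interval $I$, we have $\int_I|G(x,y;E+i\eta)|^s\,dE\le C(s,I)$, uniformly in $x,y,\eta$ and the self-adjoint operator.

Let $\phi_w(x)=1/(w-x)$. This is the Möbius map of $M_w=\begin{pmatrix}0&1\\-1&w\end{pmatrix}$, and $\|M_w\|\le1+|w|$.

Let $1/\gamma(w_1,\dots,w_m)$ be the determinant of the tridiagonal matrix with diagonal entries $w_j$ and off-diagonal entries $-1$, with $\gamma=1$ for $m=0$. Then $\gamma=y_1\cdots y_m$, where $y_0=0$ and $y_j=\phi_{w_j}(y_{j-1})$. In $T^{[n]}$ we have $G(x_0,x_n)=\gamma(w_0,\dots,w_n)$, where $w_j$ is the root value of $T^j$. Schur complementation gives, for $j\le k$,
$$\gamma(w_1,\dots,w_m)=\gamma(w_1,\dots,w_{j-1})\,\gamma(w_j-t,w_{j+1},\dots,w_k-t')\,\gamma(w_{k+1},\dots,w_m). \tag{2.4}$$
Here $t=\phi_{w_{j-1}}\circ\dots\circ\phi_{w_1}(0)$ and $t'=\phi_{w_{k+1}}\circ\dots\circ\phi_{w_m}(0)$. For $j=k$ the middle factor is $1/(w_j-t-t')$.

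**Lemma 2.1.**

1. *If $\operatorname{Im}w_j>0$ and $W_j\sim\mathrm{Ca}(w_j)$ are independent, then $|\gamma(\mathbf w)|^s\le\mathbb E|\gamma(\mathbf W)|^s$ for $s>0$.*
2. *On real sequences with entries at least $2$, $\gamma$ is positive and decreasing in each entry. For $\lambda\geq1$ it satisfies*
$$\gamma(\lambda\mathbf w)\le\lambda^{-m}\gamma(\mathbf w),\qquad\gamma(\mathbf w,\mathbf w')\ge\gamma(\mathbf w)\gamma(\mathbf w'),\qquad\|M_{w_1}\cdots M_{w_m}\|\le\frac2{\gamma(\mathbf w)}.$$

*Proof.* In part 1, $y_j(\mathbf W)\sim\mathrm{Ca}(y_j(\mathbf w))$. Thus $\mathbb E\log|\gamma(\mathbf W)|=\log|\gamma(\mathbf w)|$, and Jensen's inequality applies.

In part 2, induction shows that $0<y_j\le1$, that $y_j$ decreases in the entries and increases in $y_0\in[0,1]$, and that $y_j(\lambda\mathbf w)\le y_j(\mathbf w)/\lambda$. Up to sign, the entries of the matrix product are the full determinant and those with the first index, the last index, or both removed. Removing an end index multiplies the determinant by a number in $(0,1]$. ∎

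## 3 Regimes

Let $\hat T$ be obtained from $T$ by deleting all descendants of every vertex with more than $d^2/100$ children. A tree of maximum degree $\Delta\ge 2$ has norm at most $2\sqrt{\Delta-1}$, so $\|A_{\hat T}\|\le d/5$.

For $E\in[3d/4,2d]$, let $1/\hat w(E)$ be the root entry of $(E-A_{\hat T})^{-1}$. In (2.1) for $\hat T$, each $g_u$ is positive, decreasing in $E$, and at most $(E-d/5)^{-1}$. Hence
$$E-d/50\le\hat w(E)\le E,\qquad \hat w(E')-\hat w(E)\ge E'-E\quad\text{for }E'\ge E. \tag{3.1}$$

**Definition 3.1.** With independent copies $\hat w_j$ of $\hat w$, set
$$\Lambda(E)=\lim_{m\to\infty}\big(\mathbb E\gamma(\hat w_1(E),\dots,\hat w_m(E))\big)^{1/m},\qquad E_c=\sup\{E\in[3d/4,2d]:d\Lambda(E)\ge1\}.$$

By Lemma 2.1 and Fekete's lemma, the limit exists, equals the supremum over $m$, and is nonincreasing in $E$.

**Lemma 3.2.** $E_c=d+1+O(1/d)$.

*Proof.* All the $y_j$ lie in $[0,2/d]$, so $\mathbb E\hat w^{-1}\le\Lambda\le\mathbb E(\hat w-2/d)^{-1}$. The mean spectral measure of $\hat T$ at the root is symmetric and supported in $[-d/5,d/5]$. Its second moment is $d-O(e^{-d})$ and its fourth moment is at most $2d^2+d$. Expanding the resolvent gives
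$$d\Lambda(E)=\frac dE+\frac{d^2}{E^3}+O(d^{-2}).$$
The main term equals $1+O(d^{-2})$ at $E=d+1$, and its derivative is at most $-1/(4d)$. ∎

Most of the paper is spent on the following result.

**Theorem 3.3.**

1. *For almost every $E\in I_{\rm ext}$, we have $\operatorname{Im}g_o(E+i0)\neq0$ almost surely on the event that $T$ is infinite.*
2. *For almost every $E\in I_{\rm loc}$, we have $\sum_xe^{\kappa|x|}|G(o,x;E+i0)|<\infty$ almost surely.*

## 4 Anticoncentration

In this section $E\in\mathbb R$ and $0<\eta\le1$ are arbitrary. No bound depends on $\eta$.

### 4.1 A moment inequality

**Lemma 4.1.** $\displaystyle\mathbb E\frac{1}{1+|w|^2}=\mathbb E\frac{|g|^2}{1+|g|^2}\le\frac2d$.

*Proof.* The function $H(x)=|\operatorname{Im}x|/(1+|x|^2)$ satisfies $H(1/x)=H(x)$. By (2.1), $H(g)\ge\sum_{u\succ o}|\operatorname{Im}g_u|/(1+|w|^2)$. Let $g'$ be an independent copy of $g$. The Mecke formula and the inequality $1+|x-y|^2\le2(1+|x|^2)(1+|y|^2)$ give
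$$\mathbb EH(g)\ge d\,\mathbb E\frac{|\operatorname{Im}g'|}{1+|w-g'|^2}\ge\frac d2\,\mathbb EH(g)\;\mathbb E\frac1{1+|w|^2}.$$
Now divide by $\mathbb EH(g)\in(0,1)$. ∎

**Corollary 4.2.** *Let $Q=\sqrt d+|E|$. There is a real number $a=a(z)$ with $Q/1200\le|a|\le10Q$ and $\mathbb P(|W-a|\le|a|/20)\ge c_0$, where $c_0>0$ is absolute.*

*Proof.* Lemma 4.1 gives $\mathbb E\min(|g|^2,1)\le4/d$. So with probability at least $e^{-4}$, no child has $|g_u|>1$. Independently, the sum of $|g_u|$ over children with $|g_u|\le1$ has mean at most $2\sqrt d$. Thus $\mathbb P(|w-z|\le4\sqrt d)\ge e^{-4}/2$.

Lemma 4.1 also gives $\mathbb P(|w|\le\sqrt d/100)\le10^{-3}$. Therefore $Q/600\le|w|\le5Q$ with probability at least $0.008$.

A $\mathrm{Ca}(w)$ variable has modulus in $[|w|/2,2|w|]$ with probability bounded below. Finally, the set $\{Q/1200\le|x|\le10Q\}$ is covered by a bounded number of intervals of the required form. ∎

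### 4.2 A component with bounded density

Let $h$ be the density of the law $\nu$ of $X$. It exists because $\eta>0$.

**Proposition 4.3.** *There are absolute constants $\alpha,C>0$ such that, with $D=\exp(C\log^2(d+|E|))$,*
$$\mathbb P(h(X)\le D)\ge\alpha .$$

The proof uses the next lemma, which is proved in the appendix.

**Lemma 4.4.** *Let $a$ be sufficiently large, and let $\rho$ be a probability measure on $J=[1/(2a),2/a]$. Let $U,K,X_1,X_2,\dots$ be independent, with $X_j\sim\rho$ and $U\in[0.9a,1.1a]$. Assume that $K$ is an integer in $[512,a^2/40]$ with $\operatorname{Var}K\ge1$. If $(U-\sum_{j\le K}X_j)^{-1}$ has law $\rho$, then $\rho$ has a density with $\|\rho\|_2^2\le\exp(C\log^2a)$.*

*Proof of Proposition 4.3.* Take $a$ from Corollary 4.2. Negating $E$ and all the variables in (2.3) if necessary, we may assume $a>0$. Fix an absolute constant $\beta\in(0,c_0/2]$ with $2\beta d\le a^2/40$.

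Let $\mathcal P$ be the set of probability measures $\rho$ on $J$ with $\beta\rho\le\nu$. It is convex and weakly compact, and it is nonempty because $\nu(J)\ge c_0$.

Given $\rho\in\mathcal P$, split the Poisson process $\{X_u:u\succ o\}$ into independent processes of intensities $d\beta\rho$ and $d(\nu-\beta\rho)$. Let $X_1,\dots,X_K$ be the points of the first. Then $W=U-\sum_{j\le K}X_j$, with $U$ independent of the first process. Consider the event
$$\Omega=\{\beta d/2\le K\le2\beta d\}\cap\{0.9a\le U\le1.1a\}.$$
When $K$ is in this range, $0\le\sum_jX_j\le a/20$. Hence $\mathbb P(\Omega)\ge c_0-o_d(1)\ge\beta$, and $X\in J$ on $\Omega$. So the conditional law $\rho'$ of $X$ given $\Omega$ belongs to $\mathcal P$.

The map $\rho\mapsto\rho'$ is weakly continuous, because compound Poisson laws depend continuously on their intensities and $U$ has no atoms. By the Schauder–Tychonoff theorem it has a fixed point $\rho$. Conditioning on $\Omega$ preserves the independence of $U$, $K$ and the $X_j$, so Lemma 4.4 applies to $\rho$.

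The set $\{h>D\}$ has Lebesgue measure at most $1/D$. For a suitable $C$, this gives $\rho(h>D)\le\|\rho\|_2D^{-1/2}\le1/2$. Thus $\nu(h\le D)\ge\beta/2$. ∎

Call a marked tree *smooth* if its root has a child $u$ with $h(X_u)\le D$. By Proposition 4.3 and the Mecke formula,
$$\mathbb P(T\text{ is not smooth})\le e^{-\alpha d},\qquad W\text{ has density at most }dD\text{ on }\{T\text{ is smooth}\}. \tag{4.1}$$

### 4.3 Robust vertices

Smoothness depends on $z$. We now give a substitute that depends only on the tree.

Let $\mathcal R_0=T$. Put $v$ in $\mathcal R_{n+1}$ if it has at least three children that lie in $\mathcal R_n$ together with all of their own children. These sets decrease, and we call the vertices of $\mathcal R=\bigcap_n\mathcal R_n$ *robust*. A vertex is *sturdy* if it and all its children are robust. By local finiteness, a vertex $v$ is robust exactly when it has at least three sturdy children. Both properties depend only on $T_v$.

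**Lemma 4.5.** *We have $\mathbb P(o\notin\mathcal R)\le e^{-d/4}$. Let $T^\circ$ be obtained from $T$ by deleting the edges with both endpoints in $\mathcal R$. Almost surely all components of $T^\circ$ are finite.*

*Proof.* Suppose $\mathbb P(o\notin\mathcal R_n)\le e^{-d/4}$. Then a child qualifies in the definition of $\mathcal R_{n+1}$ with probability at least $1-(1+d)e^{-d/4}\ge1/2$. So $\mathbb P(o\notin\mathcal R_{n+1})\le\mathbb P(\mathrm{Poisson}(d/2)\le2)\le e^{-d/4}$.

A path of length $2n$ in $T^\circ$ contains $n$ disjoint edges, each with an endpoint outside $\mathcal R$. If $x_j$ is not robust in $T^{[2n]}$, then it is not robust in $T^j$. By (2.2), the expected number of such paths from $o$ is at most $(2d^2e^{-d/4})^n$, which tends to zero. The same holds in every $T_v$. ∎

Let $\Xi$ be the event that the root has at least two sturdy children. Note that $\mathbb P(\Xi^c)\le e^{-d/4}$.

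**Proposition 4.6** (Wegner estimate). *On $\Xi$, the variable $W$ has density at most $B_*(E)$, where $B_*$ is locally bounded and does not depend on $\eta$.*

*Proof.* Let $f\le h$ be the density of $X$ on the event that $o$ is sturdy. By the Mecke formula for pairs, $W$ has density at most $d^2\|f*f\|_\infty\le d^2\|f\|_2^2$ on $\Xi$. It remains to bound $\|f\|_2$.

For $t\ge D$, put $\epsilon(t)=\int_{f>t}f$. Call $v$ *covered* if it has a sturdy child $u$ with $f(X_u)\le t$. By Proposition 4.3 and Lemma 4.5, $\int_{f\le t}f\ge\alpha/2$. A robust vertex that is not covered has at least two sturdy children with $f(X_u)>t$ and none with $f(X_u)\le t$. Hence
$$\mathbb P(o\text{ is robust and not covered})\le\tfrac12e^{-\alpha d/2}(d\epsilon(t))^2. \tag{4.2}$$
On the event that $o$ is covered, $W$ has density at most $dt$. Equivalently, on this event the density of $X$ at $x$ is at most $dt/x^2$.

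Let $\mathcal E$ be the event that $o$ and all its children are covered. The density of $X$ on $\mathcal E$ at $x$ equals the density at $1/x$ of the measure $S\mapsto\mathbb E[W^2;\mathcal E,W\in S]$. We bound this measure using
$$W^2\le(N_o+2)\Big(E^2+\eta^2\zeta_o^2+\sum_{u\succ o}X_u^2\Big).$$
For the first term, integrate over the value of a child that covers $o$. For the second, integrate over $\eta\zeta_o$, whose density at $y$ is at most $y^{-2}$. For the third, integrate over $X_u$, using that $u$ is covered. With the Mecke formula, these give the density bound
$$E^2d(d+3)t+(d+2)+d^2(d+3)t\le Lt/2,\qquad L:=8d^3(1+E^2).$$

So on $\{f>Lt\}$, at least half of $f$ comes from the event that $o$ is sturdy and $\mathcal E$ fails. On that event, $o$ or one of its children is robust and not covered. By (4.2),
$$\epsilon(Lt)\le(1+d)d^2e^{-\alpha d/2}\epsilon(t)^2\le\epsilon(t)^2/2 .$$
Thus $\epsilon(L^nD)\le2^{1-2^n}$, and $\|f\|_2^2\le D+\sum_{n\ge0}L^{n+1}D\,2^{1-2^n}$. ∎

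## 5 Concentration Outside the Bulk

**Proposition 5.1.** *If $E\ge d^{3/4}$ and $0<\eta\le e^{-E^2}$, then $\mathbb P(|W-E|>E/4)\le e^{-E^2/20}$.*

*Proof.* We use a continuity argument on the connected set $\mathcal D=\{z:E\ge d^{3/4},\ 0<\eta\le e^{-E}\}$. Let $p(z)=\mathbb P(|X|>2/E)$, which is continuous in $z$.

Call $v$ a *defect* if $N_v>E^2/16$ or $\eta|\zeta_v|>E/8$. This has probability $p_0\le e^{-E^2/16}+\eta$. If $v$ is not a defect and all its children have $|X_u|\le2/E$, then $|W_v-E|\le E/4$, and so $|X_v|\le2/E$. In particular,
$$\mathbb P(|W-E|>E/4)\le p_0+dp. \tag{5.1}$$

Let $k=4\lceil\log^3E\rceil$. If $|X_o|>2/E$, then either there is a defect before generation $k$, or some $x$ with $|x|=k$ has $|X_x|>2/E$. By (2.2),
$$p\le kd^kp_0+d^kp\,\sup_y\mathbb P\big(|\phi_{W_1}\circ\dots\circ\phi_{W_k}(y)|>2/E\big), \tag{5.2}$$
where the $W_j$ are the root values of independent marked trees.

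Put $Z_k=W_k-y$ and $Z_j=W_j-1/Z_{j+1}$. The event in (5.2) is $Z_1\in I_0:=(-E/2,E/2)$. It forces $Z_{m+1}\in I_m$, where $I_m=\phi_{W_m}(I_{m-1})$. If $W_1,\dots,W_m$ are within $E/4$ of $E$, induction gives $I_m\subset I_0$ and $|I_m|\le E(16/E^2)^m$.

Except with probability $e^{-\alpha dk/4}$, the tree with index $m+1$ is smooth for some $m\ge3k/4$. We integrate over $W_{m+1}$ using (4.1). The supremum in (5.2) is then at most
$$k(p_0+dp)+e^{-\alpha dk/4}+kdDE\,(8E^{-3/2})^k .$$
Since $8dE^{-3/2}\le e^{-1}$ and $\log D\le C\log^2E$, the last two terms sum to at most $d^{-k}/4$. Also $kd^{k+1}\le e^{E/8}$. Therefore $p\le e^{E/8}(p_0+p^2)+p/4$, and on $\mathcal D$,
$$p\le e^{-E/4}\quad\Longrightarrow\quad p\le2e^{E/8}p_0\le e^{-E/2}. \tag{5.3}$$

So the set $\{p\le e^{-E/4}\}$ is open and closed in $\mathcal D$. It is nonempty by Lemma A.1, hence it is all of $\mathcal D$. For $\eta\le e^{-E^2}$, the claim now follows from (5.1) and the bound $p\le 2e^{E/8}p_0$. ∎

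Set $\varepsilon_E=e^{-E^2/50}$. Note that $\varepsilon_E\le\tau^{10}$ for $E\ge3d/4$.

**Corollary 5.2.** *If $3d/4\le E\le2d$ and $0<\eta\le e^{-E^2}$, then $\mathbb P(|W-\hat w(E)|>\varepsilon_E)\le\varepsilon_E$.*

*Proof.* Outside an event of probability at most $(d+1)e^{-E^2/20}$, we have $N_o\le d^2/100$ and every child has $|W_u-E|\le E/4$. Let $\hat w_u$ be the value of $\hat w(E)$ for $T_u$. Outside the exceptional event, $|W_u-\hat w_u|\le E$ and
$$|W-\hat w|\le\eta|\zeta_o|+2E^{-2}\sum_{u\succ o}|W_u-\hat w_u|.$$
Hence $\Delta=\mathbb E\min(|W-\hat w|,E)$ satisfies
$$\Delta\le E(d+1)e^{-E^2/20}+C\sqrt{\eta E}+2dE^{-2}\Delta.$$
This gives $\Delta\le\varepsilon_E^2$, and Markov's inequality finishes the proof. ∎

## 6 Extended Regime

Fix $0<E<E_c-\tau$ such that $g_o(E+i0)$ almost surely exists and is finite and nonzero. By (S1) and Fubini's theorem, this covers almost every such $E$. Constants in this section may depend on $d$ and $E$.

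By (2.1), $g_o(E+i0)$ is real exactly when $g_u(E+i0)$ is real for all children $u$. So the probability $p$ of this event solves $p=e^{-d(1-p)}$. Thus $p$ is either $1$ or the extinction probability. Finite trees give real values, so Theorem 3.3(1) follows once we refute the following.

**Assumption.** *The boundary value $g^0=g_o(E+i0)$ is almost surely real.*

Write $w^0=1/g^0$. Since $W\sim\mathrm{Ca}(w)$ given $T$, the pair $(T,W)$ converges in law to $(T,w^0)$ as $\eta\to0$. Let $\Phi_n\in SL_2(\mathbb R)$ be a product of $n$ independent copies of $M_{w^0}$.

### 6.1 The random walk

**Lemma 6.1.** $\liminf_n(\mathbb E\|\Phi_n\|^{-1})^{1/n}>1/d$.

*Proof.* The left side is at least $\mathbb E(1+|w^0|)^{-1}$. If $E\le d^{3/4}$, Corollary 4.2 bounds this below by $c_0/(1+22d^{3/4})>1/d$. If $d^{3/4}\le E\le3d/4$, Proposition 5.1 bounds it below by $(1-o_d(1))/(1+15d/16)>1/d$.

Now let $E\ge3d/4$ and $E'=E+\tau/2$, so that $d\Lambda(E')\ge1$. By Corollary 5.2, the event $\mathcal A=\{|w^0-\hat w(E)|\le\varepsilon_E\}$ has probability at least $1-\varepsilon_E$. On $\mathcal A$, (3.1) gives $(1+\frac\tau{8d})w^0\le\hat w(E')$. By Lemma 2.1,
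$$\mathbb E\|\Phi_n\|^{-1}\ge\tfrac12\Big(1+\frac\tau{8d}\Big)^n\,\mathbb E\big[\gamma(\hat w_1(E'),\dots,\hat w_n(E'));\ \mathcal A_1\cap\dots\cap\mathcal A_n\big].$$
By (2.4) and (3.1), changing one $\hat w_j$ changes $\gamma$ by a factor of at most $2$. Inserting the events $\mathcal A_j$ one at a time shows that the last expectation is at least $(1-2\varepsilon_E)^n\,\mathbb E\gamma$. Since $\varepsilon_E\le\tau^{10}$, the lemma follows. ∎

**Lemma 6.2.** *On every compact subset of $SL_2(\mathbb R)$, the law of $\Phi_6$ dominates a positive multiple of Haar measure.*

*Proof.* Take a subsequential weak limit of the measures $h\mathbf 1_{h\le D}\,dx$ as $\eta\to0$. By Proposition 4.3, the law of $g^0$ dominates a nonzero measure with bounded density. The convolution square of that measure has a continuous density, which is positive on some interval.

The law of $g^0$ also has an atom at $1/E$, from the tree with one vertex. For each integer $m>E^2$ it has an atom at $E/(E^2-m)<0$, from the star with $m$ leaves. Finite sums of these atoms are dense in $\mathbb R$. Since $E-w^0$ is a Poisson sum of copies of $g^0$, every real number has a neighborhood on which the law of $w^0$ dominates a positive multiple of Lebesgue measure. So this law dominates a continuous, everywhere positive density.

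The identity
$$M_aM_bM_c=\begin{pmatrix}-b&bc-1\\1-ab&abc-a-c\end{pmatrix}$$
defines a diffeomorphism from $\{b\ne0\}$ onto $\{M:M_{11}\ne0\}$. Hence the law of $\Phi_3$ dominates a lower semicontinuous density $F$ that is positive almost everywhere. The convolution $F*F$ is lower semicontinuous and everywhere positive, so it is bounded below on compact sets. ∎

The group acts by isometries on the lower half-plane with its hyperbolic metric. Take the base point $\star=-i$, and put $\ell(M)=\operatorname{dist}(M\star,\star)=2\log\|M\|$.

**Lemma 6.3.** *Let $\mathcal B$ be a closed hyperbolic ball about $\star$ of radius $r\geq1$. There is an $m$ such that $d^m\,\mathbb P(\Phi_m(x)\in\operatorname{int}\mathcal B)\ge2$ for all $x\in\mathcal B$.*

*Proof.* Write $\Phi_{2n+6}=M\Gamma M'$, with independent factors of lengths $n,6,n$. Suppose that $\ell(M),\ell(M')\in[R,R+1)$ for an integer $R\geq0$. Then $M^{-1}\star$ is at distance in $[R,R+1)$ from $\star$.

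If $\Gamma$ is Haar distributed on $\{\ell\le1\}$, then $\Gamma M'\star$ is at distance in $[R-1,R+2]$ from $\star$, in a uniformly random direction. When the two directions differ by at most $e^{-R-1}$, the two points are within distance $3$, which means $\ell(M\Gamma M')\le3$. By Lemma 6.2, the true conditional probability of this event is therefore at least $ce^{-R}$.

Let $R_0=\lceil2n\log d\rceil$. The Cauchy–Schwarz inequality gives
$$\mathbb P(\ell(\Phi_{2n+6})\le3)\ge c\sum_{R<R_0}e^{-R}\,\mathbb P\big(\ell(\Phi_n)\in[R,R+1)\big)^2\ge\frac c{R_0}\big(\mathbb E\|\Phi_n\|^{-1}-d^{-n}\big)_+^2 .$$
By Lemma 6.1, $d^{2n}$ times this probability tends to infinity.

On this event, $\Phi_{2n+6}(x)$ is within $r+3$ of $\star$. By Lemma 6.2, six further steps send it into $\operatorname{int}\mathcal B$ with probability at least $c(r)>0$. Take $m=2n+12$ with $n$ large. ∎

### 6.2 Proof of Theorem 3.3(1)

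We first find a ball $\mathcal B$ such that $P_\eta:=\mathbb P(g_o(E+i\eta)\in\mathcal B)$ is positive for all small $\eta$. Fix an integer $m_0>E^2$. The star with $m_0$ leaves has root value $g_*(z)=z/(z^2-m_0)$, with $g_*(E)<0$ and $g_*'(E)<0$.

Consider the tree whose root has as children $k=\lceil1/\eta\rceil$ such stars and $j$ leaves. For this tree, $w=z-kg_*(z)-j/z$. We can choose $j=O(1/\eta)$ so that $0\le\operatorname{Re}w\le1/E$, and then $c\le\operatorname{Im}w\le C$. So $g_o$ lies in a ball $\mathcal B$ about $\star$ that does not depend on $\eta$. Every finite tree has positive probability, so $P_\eta>0$. By the Assumption, $P_\eta\to0$.

Take $m$ from Lemma 6.3. For $|x|=m$, consider the event that $g_o\in\mathcal B$ and that $x$ is the only vertex of generation $m$ with $g_x\in\mathcal B$. These events are disjoint.

In $T^{[m]}$ we have $g_{x_0}=\Phi_m^\eta(g_{x_m})$, where $\Phi^\eta_m=\phi_{w_0}\circ\dots\circ\phi_{w_{m-1}}$ depends only on $T^0,\dots,T^{m-1}$. The other vertices of generation $m$ lie in these same trees. The probability that one of them has its value in $\mathcal B$ is at most $md^mP_\eta$. So (2.2) gives
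$$P_\eta\ge d^mP_\eta\Big(\inf_{y\in\mathcal B}\mathbb P(\Phi_m^\eta(y)\in\mathcal B)-md^mP_\eta\Big).$$
Almost surely, $\Phi^\eta_m\to\Phi_m$ uniformly on $\mathcal B$. By compactness of $\mathcal B$, Fatou's lemma and Lemma 6.3, the infimum is at least $2d^{-m}-o(1)$. Thus $P_\eta\ge(2-o(1))P_\eta$, which contradicts $P_\eta>0$. ∎

## 7 Localized Regime

Fix $E>E_c+\tau$ and $0<\eta\le e^{-E^2}$. Put
$$s=1-\tau^2,\qquad q=2/s,\qquad\theta=(1-2\kappa)/d.$$
If $E\le2d$, call a marked tree *typical* when $|W-\hat w(E)|\le\varepsilon_E$. If $E>2d$, call it typical when $|W-E|\le E/4$. By Section 5, a tree is atypical with probability at most $\varepsilon_E$.

**Lemma 7.1.** *For $m$ independent marked trees, $\mathbb E[\gamma(W_1,\dots,W_m)^s;\text{ all are typical}]\le\theta^m$.*

*Proof.* If $E>2d$, then $\gamma\le(1.4d)^{-m}$, which suffices.

Otherwise let $E'=E-\tau/2$, so that $d\Lambda(E')<1$. By (3.1), a typical tree has $(1+\frac\tau{8d})\hat w(E')\le W\le3d$. The upper bound gives $\gamma\ge(3d)^{-m}$, and so $\gamma^s\le(3d)^{m\tau^2}\gamma$. By Lemma 2.1 and the supremum formula for $\Lambda$, the expectation is at most
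$$(3d)^{m\tau^2}\Big(1+\frac\tau{8d}\Big)^{-m}\Lambda(E')^m\le\theta^m .\qquad∎$$

### 7.1 Transfer operators

The map $\mathcal Uf(x)=|x|^{-s}f(1/x)$ is an isometry of $L^q(\mathbb R)$. For an event $\mathcal A$ of the marked tree, define
$$\mathcal C_{\mathcal A}f(y)=\mathbb E[f(W-y);\mathcal A],\qquad\mathcal K_{\mathcal A}=\mathcal C_{\mathcal A}\,\mathcal U .$$
We write $\mathcal K$ when $\mathcal A$ is the whole space. All operator norms are on $L^q$, and $\|\mathcal K_{\mathcal A}\|\le\mathbb P(\mathcal A)$.

If $W$ has density at most $B\ge1$ on $\mathcal A$, then for every real $b$,
$$\sup|\mathcal C_{\mathcal A}f|\le B\|f\|_q,\qquad\big\|\mathcal C_{\mathcal A}|\cdot-b|^{-s}\big\|_q\le4B\tau^{-2}. \tag{7.1}$$
The first bound is Hölder's inequality. The second is Young's inequality, since $|x|^{-s}$ has $L^1$ norm $2\tau^{-2}$ on $[-1,1]$ and $L^q$ norm at most $2$ outside.

**Proposition 7.2.** *We have $\|\mathcal K^n\|\le B_1\big((1-\kappa)/d\big)^n$ for all $n\geq0$, where $B_1=Cd^4D^2\tau^{-2}$.*

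*Proof.* We use the subscript $0$ for "typical", $1$ for "typical and smooth", and $2$ for "typical and not smooth". Thus $\mathcal K_0=\mathcal K_1+\mathcal K_2$, and $\|\mathcal K_2\|\le e^{-\alpha d}\le\theta/2$.

By (2.4), $\gamma(x,W_1,\dots,W_m)=\gamma(W_1,\dots,W_m)/(x-b)$, where $b$ depends only on the $W_j$. Writing out the operators, we get
$$|\mathcal U\mathcal K_0^mf(x)|\le\sup|f|\cdot\mathbb E\big[\gamma(W_1,\dots,W_m)^s|x-b|^{-s};\text{ all are typical}\big].$$
Now $\mathcal K_1\mathcal K_0^m\mathcal K_1=\mathcal C_1(\mathcal U\mathcal K_0^m)\mathcal C_1\mathcal U$. So (4.1), (7.1) and Lemma 7.1 give
$$\|\mathcal K_1\mathcal K_0^m\mathcal K_1\|\le4(dD)^2\tau^{-2}\theta^m .$$

Expand $(\mathcal K_1+\mathcal K_2)^n$ according to the first and last occurrence of $\mathcal K_1$. This gives
$$\|\mathcal K_0^n\|\le\Big(\frac\theta2\Big)^n+n\Big(\frac\theta2\Big)^{n-1}+\sum_{j+k\le n-2}\Big(\frac\theta2\Big)^{j+k}4(dD)^2\tau^{-2}\theta^{n-j-k-2}\le B_1\theta^n .$$
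Finally, $\|\mathcal K-\mathcal K_0\|\le\varepsilon_E$. Expanding according to the atypical positions gives
$$\|\mathcal K^n\|\le\sum_k\binom nk\varepsilon_E^kB_1^{k+1}\theta^{n-k}=B_1(\theta+B_1\varepsilon_E)^n .$$
Since $E\ge d$, we have $\varepsilon_E\le\tau^{10}e^{-E^2/100}$. Hence $B_1\varepsilon_E\le\tau^8\le\kappa/d$. ∎

### 7.2 Proof of Theorem 3.3(2)

Constants here may depend on $d$ and $E$, but not on $\eta$. By (2.2),
$$\mathbb E\sum_{|x|=n}|G(o,x)|^s=d^n\,\mathbb E|\gamma(w_0,\dots,w_n)|^s .$$
Let $\Xi_j$ be the event $\Xi$ for $T^j$. Define
$$e_m(z)=\mathbb E\big[|\gamma(w_1,\dots,w_m)|^s;\ \Xi_1^c\cap\dots\cap\Xi_m^c\big],\qquad S(z)=\sum_{m\ge0}(2d)^me_m(z)\geq1.$$

The case where no $\Xi_j$ occurs contributes $e_{n+1}$. Otherwise let $j\le k$ be the first and last indices at which $\Xi$ occurs, and factor $\gamma$ by (2.4).

Condition on the trees in the two outer blocks. By Lemma 2.1(1), we may replace the arguments of the middle factor by Cauchy variables. This replaces each $w_l$ by $W_l$, and it replaces $t,t'$ by independent real shifts. For real $t,t'$ and $j<k$,
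$$\mathbb E\big[|\gamma(W_j-t,\dots,W_k-t')|^s;\Xi_j\cap\Xi_k\big]=\big(\mathcal K_\Xi\,\mathcal K^{k-j-1}\,\mathcal C_\Xi|\cdot-t'|^{-s}\big)(t)\le C\Big(\frac{1-\kappa}d\Big)^{k-j},$$
by Proposition 4.6, (7.1) and Proposition 7.2. The bound is uniform in $t,t'$. For $j=k$ it follows directly from Proposition 4.6.

The outer blocks are independent and contribute $e_je_{n-k}$. Since $e^\kappa(1-\kappa)<1$, summing over $j,k,n$ gives
$$\mathbb E\sum_xe^{\kappa|x|}|G(o,x;z)|^s\le C\,S(z)^2 . \tag{7.2}$$

The quantity $\gamma(w_1,\dots,w_m)$ is a resolvent entry of a tree, and the events $\Xi_j$ do not depend on $z$. So for a bounded interval $I$, (S3) gives
$$\int_IS(E+i\eta)\,dE\le C(s,I)\sum_m(2de^{-d/4})^m,$$
uniformly in $\eta$. By Fatou's lemma, $\liminf_{l\to\infty}S(E+i/l)<\infty$ for almost every $E$.

A second use of Fatou's lemma, in (7.2), shows that $\sum_xe^{\kappa|x|}|G(o,x;E+i0)|^s$ is almost surely finite for almost every $E$. Since $s<1$, the sum is also finite without the exponent. ∎

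## 8 Spectral Decomposition

**Lemma 8.1.** *Assign to each rooted tree $t$ a set $B(t)\subset\mathbb R$, jointly measurably, such that $B(T)$ is almost surely Lebesgue null. Then almost surely on $\{o\in\mathcal R\}$, we have $\mu_o(B(T_u))=0$ for every child $u$ of $o$.*

*Proof.* Fix a tree $t$ with root value $g'$. Attach it to the root of $T$ as an extra branch, and let $\mu_o^t$ be the resulting spectral measure. Its Stieltjes transform is
$$\frac1{w-g'}=\mathbb E\Big[\frac1{W-g'}\,\Big|\,T\Big].$$
The function $x\mapsto-\operatorname{Im}(x-g')^{-1}$ is positive and has integral $\pi$. By Proposition 4.6, the imaginary part of the transform of $\mathbb E[\mu_o^t;\Xi]$ is at most $\pi B_*(E)$ in absolute value. So this averaged measure is absolutely continuous, and it vanishes on $B(t)$ whenever $B(t)$ is null.

A robust root still has two sturdy children after any one branch is removed. Let $T'$ be an independent copy of $T$. The Mecke formula gives
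$$\mathbb E\Big[\sum_{u\succ o}\mu_o(B(T_u));\ o\in\mathcal R\Big]\le d\,\mathbb E\big[\mu_o^{T'}(B(T'));\ \Xi\big]=0.\qquad∎$$

Call a function $\psi$ *localized* if $\sum_xe^{\kappa|x|}|\psi(x)|<\infty$. This does not depend on the choice of root. Let $\Pi_E$ be the spectral projection of $A$ onto $\{E\}$.

**Proposition 8.2.** *Almost surely the following hold for every $v\in\mathcal R$. The measure $\mu_v$ is absolutely continuous on $I_{\rm ext}$ and pure point on $I_{\rm loc}$. Moreover, $\Pi_E\delta_v$ is localized for every $E\in I_{\rm loc}$.*

*Proof.* A robust vertex remains robust when it is taken as the root. By unimodularity it suffices to treat $v=o$.

For infinite $t$, let $B(t)$ be the set of $E\in I_{\rm ext}$ at which the root value of $t$ has no finite nonreal limit. For finite $t$, let $B(t)$ be empty. By Theorem 3.3(1) and Fubini's theorem, $B(T)$ is almost surely null. Let $u$ be a sturdy child of $o$, so that $T_u$ is infinite. By (2.1), $|g_o|\le1/|\operatorname{Im}g_u|$. So by (S2), the singular part of $\mu_o$ in $I_{\rm ext}$ is carried by $B(T_u)$. It vanishes by Lemma 8.1.

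Next let $B(t)$ be the set of $E\in I_{\rm loc}$ at which the root column of the resolvent of $t$ does not converge pointwise to a localized function. By Theorem 3.3(2) and Lemma 8.1, $\mu_o$-almost every $E\in I_{\rm loc}$ lies outside all the sets $B(T_u)$, $u\succ o$.

For such an $E$, let $\psi(o)=1$, and on each $T_u$ let $\psi$ be this limiting column. Then $\psi$ is localized, and pointwise
$$(E-A)\psi=w_o(E+i0)\,\delta_o .$$
By essential self-adjointness, $\psi$ is in the domain of $A$. Hence $w_o(E+i0)=\langle\psi,(E-A)\psi\rangle$ is real. If it is nonzero, then $g_o(E+i0)$ is real and finite, and by (S1) and (S2) such energies form a $\mu_o$-null set.

So $\mu_o$-almost every $E\in I_{\rm loc}$ is an eigenvalue. There are only countably many eigenvalues, so $\mu_o$ is pure point on $I_{\rm loc}$. At an atom $E$, (2.1) gives
$$\Pi_E\delta_o=\lim_{\eta\to0}i\eta\,G(\cdot,o;E+i\eta)=\mu_o(\{E\})\,\psi ,$$
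which is localized. At other energies $\Pi_E\delta_o=0$. ∎

**Lemma 8.3.** *Let $\mathcal H$ be the closed span of $\{e^{itA}\delta_v:v\in\mathcal R,\ t\in\mathbb R\}$. Almost surely $\mathcal H^\perp$ is spanned by finitely supported eigenfunctions.*

*Proof.* The subspace $\mathcal H^\perp$ reduces $A$, and its elements vanish on $\mathcal R$. On functions vanishing on $\mathcal R$, the operator $A$ acts pointwise as the adjacency operator of $T^\circ$. By Lemma 4.5, the latter is a direct sum of finite matrices.

So for $\psi\in\mathcal H^\perp$, the vector $(z-A)^{-1}\psi$ can be computed on each component of $T^\circ$ separately. It follows that the spectral measure of $\psi$ is carried by $\mathbb A$. Hence $\mathcal H^\perp$ is spanned by eigenfunctions that vanish on $\mathcal R$. The restriction of such an eigenfunction to a component of $T^\circ$ satisfies the same eigenvalue equation on $T$ and vanishes on $\mathcal R$, so it also lies in $\mathcal H^\perp$. ∎

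*Proof of Theorem 1.2.* The asymptotics of $E_c$ are Lemma 3.2. By Proposition 8.2, the restriction of $A$ to $\mathcal H$ is absolutely continuous on $I_{\rm ext}$. By Lemma 8.3, $\mathcal F^\perp\subset\mathcal H$. Positivity of the density follows from Theorem 3.3(1), (S1) and Fubini's theorem. This proves part 1.

By Proposition 8.2 and Lemma 8.3, the spectral subspace of $I_{\rm loc}$ is spanned by finitely supported eigenfunctions together with the vectors $\Pi_E\delta_v$, for $v\in\mathcal R$ and $E\in I_{\rm loc}$. All of these are localized. The Gram–Schmidt process in each eigenspace preserves this property, which proves part 2. ∎

## 9 Eigenvector Structure

We can couple the graphs $\mathcal G(N,\frac dN)$ with $T$ so that, for every $R$, the ball of radius $R$ about vertex $1$ eventually equals the ball about $o$. Finitely supported functions form a core for $A$. So, after these balls are identified, $F(A_N)\delta_1\to F(A)\delta_o$ in norm for every bounded continuous $F$. In particular, the spectral measure at vertex $1$ converges in law to $\mu_o$. Also, the eigenvalue distribution of $A_N$ converges to $\bar\mu$ in probability [BL10].

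*Proof of Theorem 1.3.* Theorem 1.2(1) gives $m(I)>0$. Choose a compact set $S\subset I\setminus\mathbb A$ with $\bar\mu(S)\ge m(I)-\epsilon/4$. Let $S_r\subset I$ be its closed $r$-neighborhood, for small $r>0$. With high probability, $S_r$ contains at least $(m(I)-\epsilon/2)N$ eigenvalues.

Call a vertex *heavy* if its spectral measure has an atom of mass at least $\epsilon^2$ in $S_r$. If a basis vector has its eigenvalue in $S_r$ and $|\mathbf v(x)|>\epsilon$, then $x$ is heavy. Each $x$ serves in this way for at most $\epsilon^{-2}$ basis vectors.

Being heavy is a weakly closed condition on the spectral measure. So the limit superior of the expected fraction of heavy vertices is at most $\mathbb P(o\text{ is heavy})$. This tends to zero as $r\to0$, because $\mu_o$ has finitely many atoms of that size, and by Theorem 1.2(1) none lies in $S$.

By Markov's inequality, the limit superior of the probability that there are more than $\epsilon^3N/2$ heavy vertices tends to zero with $r$. The theorem follows. ∎

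*Proof of Theorem 1.4.* Let $\psi=\chi(A)\delta_o$. By the coupling and dominated convergence,
$$\mathrm{Esc}(R,t)=\mathbb E\|\mathbf 1_{|x|>R}\,e^{itA}\psi\|^2.$$

If $\operatorname{supp}\chi\subset I_{\rm loc}$, then $\psi$ is in the pure point subspace, so its orbit under $e^{itA}$ is precompact. Hence the norm tends to zero as $R\to\infty$, uniformly in $t$.

If $\operatorname{supp}\chi\subset I_{\rm ext}$, write $\psi=\psi'+\psi''$ with $\psi'\in\mathcal F$ and $\psi''\in\mathcal F^\perp$. By Theorem 1.2(1) and the Riemann–Lebesgue lemma, $\mathbf 1_{|x|\le R}\,e^{itA}\psi''\to0$ as $t\to\infty$. Therefore
$$\liminf_{t\to\infty}\|\mathbf 1_{|x|>R}\,e^{itA}\psi\|^2\ge\|\psi\|^2-\|\psi'\|^2=\int_{\mathbb R\setminus\mathbb A}\chi^2\,d\mu_o .$$
Taking expectations proves both claims. ∎

## A Estimates

### A.1 Proof of Lemma 4.4

**Variance.** Let $X\sim\rho$. Then $\operatorname{Var}(1/X)\ge\operatorname{Var}(K)(\mathbb EX)^2\ge(2a)^{-2}$. Since $|x-x'|\ge(2a)^{-2}|1/x-1/x'|$ on $J$, we get $\operatorname{Var}X\ge(2a)^{-6}$.

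**Decomposition at a given scale.** Let $0<\delta\le1/(2a)$. We claim that $\rho$ is a mixture of laws on $J$, each supported in an interval of length $\delta$ and each with variance at least $\delta^2a^{-9}$.

Let $Z_1,Z_2,\dots$ be independent copies of $U-\sum_{j=2}^KX_j\in[0.85a,1.1a]$, and let $F_n=\phi_{Z_1}\circ\dots\circ\phi_{Z_n}$. Each $\phi_Z$ maps $J$ into $J$. On $J$ it satisfies
$$(2a)^{-2}\le\phi_Z'\le(2/a)^2,\qquad|(\log\phi_Z')'|\le4/a .$$
Summing a geometric series shows that $\max_JF_n'\le2\min_JF_n'$.

Let $\sigma\geq1$ be the first $n$ with $|F_n(J)|\le\delta$. This is a bounded stopping time and $\rho$ is stationary for $\phi_Z$, so $\rho=\mathbb E[(F_\sigma)_*\rho]$. Since $|F_{\sigma-1}(J)|>\delta$, we have $F_{\sigma-1}'\ge\delta a/4$, and hence $F_\sigma'\ge\delta/(16a)$. So $(F_\sigma)_*\rho$ has variance at least $\delta^2(16a)^{-2}(2a)^{-6}\ge\delta^2a^{-9}$, as claimed.

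**Linearization.** Iterate the fixed point equation through $r$ generations. Condition on all the variables $U$ and $K$ that occur, and on the mixture component used at each vertex $x$ of generation $r$. Then $X=\Psi((X_x)_x)$ is a function of at least $512^r$ independent variables. Each $X_x$ ranges over an interval of length $\delta$, has mean $\bar x\in J$, and has variance at least $\delta^2a^{-9}$.

The function $\Psi$ is holomorphic and bounded by $2/a$ on the polydisc $\{|X_x|\le3/a\}$. Indeed, at each vertex the children sum to at most $3a/40$ in modulus. Apply Cauchy's estimate to $\lambda\mapsto\Psi((\bar x+\lambda(X_x-\bar x))_x)$ on the disc $|\lambda|\le1/(a\delta)$. This gives
$$\Big|X-\Psi((\bar x)_x)-\sum_xb_x(X_x-\bar x)\Big|\le4a\delta^2 .$$
Each partial derivative $b_x$ is a product of $r$ squares of elements of $J$, so $(2a)^{-2r}\le b_x\le(2/a)^{2r}$.

**Fourier decay.** Given $|t|\ge a^{16}$, choose
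$$r=\Big\lfloor\frac{\log|t|}{16\log a}\Big\rfloor,\qquad\delta=\frac{(a/2)^{2r}}{|t|}\le|t|^{-7/8}.$$
For an independent copy $X_x'$ we have $|tb_x(X_x-X_x')|\le1$. Since $\cos y\le1-0.4y^2$ on $[-1,1]$,
$$|\mathbb Ee^{itb_xX_x}|^2\le1-0.8\,t^2b_x^2\delta^2a^{-9}\le1-0.8\cdot256^{-r}a^{-9}.$$
Multiplying over $x$ and removing the conditioning, we obtain
$$|\hat\rho(t)|\le\exp(-0.4\cdot2^ra^{-9})+4a|t|^{-3/4}.$$
Once $\log|t|\ge C\log^2a$, the first term is at most $1/|t|$. For smaller $t$ we use $|\hat\rho|\le1$. Plancherel's theorem gives the lemma. ∎

### A.2 The start of the continuity argument

**Lemma A.1.** *Fix $d$ and let $\eta=e^{-E}$. Then $\mathbb P(|X|>2/E)\le e^{-E/4}$ for all sufficiently large $E$.*

*Proof.* Let $\Delta$ be the largest number of children of a vertex before generation $k$. A closed walk of length $2k$ from $o$ is determined by its sequence of heights and by $k$ choices of a child. So there are at most $(4\Delta)^k$ such walks. Also $\mathbb E\Delta^k\le kd^k\,\mathbb EN_o^k\le kd^k\,k!\,\mathbb Ee^{N_o}$. Thus the $2k$-th moment of $\bar\mu$ is at most $C(d)^kk!$, and $\bar\mu$ has all exponential moments.

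Write $g=g'+g''$ for the contributions of $\{|\lambda|\le E/4\}$ and of its complement to the Stieltjes transform of $\mu_o$. Then $|g'|\le4/(3E)$ and $|\operatorname{Im}g'|\le\eta$. For large $E$,
$$\mathbb E|g''|\le e^E\bar\mu(|\lambda|>E/4)\le e^{-2E}.$$
So outside an event of probability $e^{-E}$, we have $|\operatorname{Re}g|\le3/(2E)$ and $|\operatorname{Im}g|\le2e^{-E}$. For such $g$, a $\mathrm{Ca}(g)$ variable exceeds $2/E$ in modulus with probability at most $4Ee^{-E}$. ∎
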